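# A geometric characterization of Hardy inequalities on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dyda and Vähäkangas proved a fractional Hardy inequality on plump open sets whose boundary is either everywhere thin or everywhere fat. We replace these hypotheses by a necessary and sufficient condition, valid for every proper open subset of a doubling metric measure space. The condition compares the volumes of three boundary collars. For plump sets in $\mathbb R^d$ it says that each boundary ball is either thin or fat, where the alternative may change with location and scale. The same dichotomy, imposed on the complement, characterizes all open sets that admit the classical $p$-Hardy inequality, $1<p<\infty$.

## 1. Introduction

### 1.1. Known results

Let $D$ be a nonempty proper open subset of a metric measure space $(X,\rho,\mu)$, and put $\delta_x=\operatorname{dist}(x,X\setminus D)$. Building on [D], Dyda and Vähäkangas [DV1] gave a sufficient covering condition for

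$$
\int_D\frac{|u(x)|^p}{\phi(\delta_x)}\,d\mu(x)\le c\int_D\int_{D\cap B(x,R\delta_x)}\frac{|u(x)-u(y)|^p}{\phi(\delta_x)\,\delta_x^d}\,d\mu(y)\,d\mu(x) \tag{1.1}
$$

to hold, with some $c,R>0$, whenever the left side is finite. For $X=\mathbb R^d$ and $\phi(t)=t^\eta$, their theorem applies if $D$ is plump and one of the following holds:

* **(T)** $\overline{\dim}_A\,\partial D<d-\eta$, and $D$ is unbounded;
* **(F)** $\underline{\dim}_A\,\partial D>d-\eta$, and $D$ is bounded or $\partial D$ is unbounded.

Here $\overline{\dim}_A$ and $\underline{\dim}_A$ are the upper and lower Assouad dimensions. The strongest related results known to me are as follows.

*Sufficient conditions.* Some non-plump sets are covered by a fatness condition on the visible boundary [ILTV]. That paper also shows that fatness of the boundary alone is not sufficient. For the gradient inequality, it suffices that the complement be fat [A, Le, W] or thin [KZ, L2], and one may also remove a thin set from an open set with fat complement [L2, §7]. Fractional analogues for the energy over the whole space appear in [EK]. The recent paper [CFXYYZ] treats all open sets, but replaces $\delta_x$ by a capacitary distance.

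*Necessary conditions.* If the gradient $p$-Hardy inequality holds, then locally the complement has Hausdorff dimension above $d-p$ or Assouad dimension below $d-p$ [KZ, L2]. For bounded sets and $p>1$, the fractional inequality with energy over the whole space self-improves in both exponents [EK].

*Characterizations.* For general open sets, the known characterizations are analytic. They use barriers [A], or the capacities of all compact subsets [DV2, LS]. Fatness characterizes the stronger pointwise inequalities [IMV]. For the gradient inequality in the borderline case $p=d$, there is a geometric characterization by uniform perfectness; see [KS].

### 1.2. The main theorem

Throughout, balls are open and $\mu$ is a doubling Borel measure:
$$0<\mu(B(x,2r))\le C_\mu\,\mu(B(x,r))<\infty .$$
The Borel function $\phi:(0,\infty)\to(0,\infty)$ satisfies, for some $A\ge1$ and $0<a\le b<\infty$,

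$$
A^{-1}(t/\ell)^a\le\frac{\phi(t)}{\phi(\ell)}\le A(t/\ell)^b,\qquad 0<\ell\le t. \tag{1.2}
$$

We make no assumption on the open set $\emptyset\ne D\subsetneq X$. Let $d\nu=d\mu/\phi(\delta_x)$ on $D$. Functions on $D$ are extended by zero. We write $\operatorname{Lip}_0(D)$ for the Lipschitz functions on $X$ whose support is bounded and at positive distance from $X\setminus D$.

Fix a Borel set $Y$ with $D\subset Y\subset X$. The choice $Y=D$ gives the regional inequalities of [DV1], and $Y=X$ gives the energy over the whole space. Consider two properties.

**(H$_p$)** There are $c,R>0$ such that, for all $u\in L^p(\nu)$,
$$
\int_D|u|^p\,d\nu\le c\int_D\int_{Y\cap B(x,R\delta_x)}\frac{|u(x)-u(y)|^p}{\mu(B(x,\delta_x))}\,d\mu(y)\,d\nu(x).
$$

**(J$_p$)** There is $c>0$ such that, for all $u\in\operatorname{Lip}_0(D)$,
$$
\int_D|u|^p\,d\nu\le c\int_Y\int_{Y\setminus\{x\}}\frac{|u(x)-u(y)|^p}{\phi(\rho(x,y))\,\mu(B(x,\rho(x,y)))}\,d\mu(y)\,d\mu(x).
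$$

In $\mathbb R^d$, or in any Ahlfors $d$-regular space, (H$_p$) with $Y=D$ is exactly (1.1).

For a Borel set $B$, define the normalized collar volume
$$
M(B,t)=\frac{\mu(\{y\in Y\cap B:\delta_y\le t\})}{\phi(t)} .
$$
Fix any $E\subset X\setminus D$ such that $\operatorname{dist}(x,E)=\delta_x$ for all $x\in D$. One may always take $E=X\setminus D$, and in $\mathbb R^d$ also $E=\partial D$.

**Theorem 1.** *Let $\Lambda>1$. There is $\tau=\tau(C_\mu,A,a,b,\Lambda)>0$ such that the following are equivalent.*

**(a)** *(H$_p$) holds for some $p\in(0,\infty)$; equivalently, for all such $p$.*

**(b)** *(J$_p$) holds for some $p>b$; equivalently, for all such $p$.*

**(c)** *There is $\theta\in(0,\frac12]$ such that every ball $B=B(z,r)$ with $z\in E$ satisfies*
$$
M(B,\theta r)\le\tau\left[\frac{\mu(Y\cap\Lambda B)}{\phi(r)}+M(\Lambda B,\theta^2r)\right].
$$

**(d)** *There are $C,\gamma>0$ such that, for every ball $B=B(z,r)$ with $z\in E$ and all $0<\ell\le t\le r$,*
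$$
M(B,t)\le C\Big(\frac tr\Big)^{\gamma}\frac{\mu(Y\cap\Lambda B)}{\phi(r)}+C\Big(\frac \ell t\Big)^{\gamma}M(\Lambda B,\ell).
$$

In particular, the validity of (d) does not depend on $\Lambda$ or $E$.

### 1.3. Euclidean consequences

Now let $X=\mathbb R^d$ with Lebesgue measure. Let $\Sigma(D,Y)$ be the set of $\eta>0$ for which the geometric condition (d) holds with $\phi(t)=t^\eta$.

**Theorem 2.** *Let $\emptyset\neq D\subsetneq\mathbb R^d$ be open.*

**(i)** *The set $\Sigma(D,Y)$ is open.*

**(ii)** *Let $0<s<1$, $0<p<\infty$ and $0\le\beta<sp$. The inequality*
$$
\int_D|u|^p\delta_x^{\beta-sp}\,dx\le c\int_Y\int_Y\frac{|u(x)-u(y)|^p}{|x-y|^{d+sp}}\,\delta_x^\beta\,dy\,dx,\qquad u\in C_c^\infty(D), \tag{1.3}
$$
*holds for some $c$ if and only if $sp-\beta\in\Sigma(D,Y)$. Here $\delta_x^0=1$.*

**(iii)** *Let $1\le p<\infty$ and $\beta<p-1$. The inequality*
$$
\int_D|u|^p\delta_x^{\beta-p}\,dx\le c\int_D|\nabla u|^p\delta_x^\beta\,dx,\qquad u\in C_c^\infty(D), \tag{1.4}
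$$
*holds for some $c$ if and only if $p-\beta\in\Sigma(D,D)$, and also if and only if $p-\beta\in\Sigma(D,\mathbb R^d)$.*

Thus the validity of the unweighted fractional Hardy inequality depends only on the product $sp$. When $sp>1$, it is equivalent to the classical Hardy inequality with exponent $sp$.

We next describe $\Sigma$ by covering numbers. For a closed set $E\subset\mathbb R^d$, let $N(B,t)$ be the least number of balls of radius $t$, centred in $E$, that cover $E\cap B$.

**Definition.** Let $\alpha\in\mathbb R$ and $0<\Delta\le\infty$. The set $E$ satisfies the *$\alpha$-dichotomy up to scale $\Delta$* if there are $\theta\in(0,1)$, $\lambda>\alpha$ and $c>0$ such that every ball $B=B(z,r)$ with $z\in E$ and $r\le\Delta$ has at least one of the following properties:

* $B$ is **thin**: $\;N(B,\theta r)<\theta^{-\alpha}$;
* $B$ is **fat**: $\;N(2B,\ell)\ge c\,(r/\ell)^\lambda$ for all $0<\ell\le r$.

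**Theorem 3.** *Let $\emptyset\ne D\subsetneq\mathbb R^d$ be open, let $\eta>0$, and put $\alpha=d-\eta$.*

**(i)** *$\eta\in\Sigma(D,\mathbb R^d)$ if and only if $\mathbb R^d\setminus D$ satisfies the $\alpha$-dichotomy up to scale $\infty$.*

**(ii)** *Suppose that, for some $\kappa>0$, we have $|D\cap B(z,t)|\ge\kappa t^d$ for all $z\in\partial D$ and $0<t<\operatorname{diam}D$. This holds for every plump set. Then $\eta\in\Sigma(D,D)$ if and only if $\partial D$ satisfies the $\alpha$-dichotomy up to scale $\operatorname{diam}D$ and, when $D$ is bounded, $\partial D$ has lower Minkowski dimension greater than $\alpha$.*

Condition (T) is the case in which all balls are thin, and (F) is the case in which all balls are fat. Theorems 2(iii) and 3(i) give a quantitative form of the Koskela–Zhong dichotomy that is also sufficient.

**Corollary 4.** *Let $1<p<\infty$. An open set $\emptyset\ne D\subsetneq\mathbb R^d$ admits the inequality $\int_D|u|^p\delta_x^{-p}\,dx\le c\int_D|\nabla u|^p\,dx$ on $C_c^\infty(D)$ if and only if its complement satisfies the $(d-p)$-dichotomy up to scale $\infty$.*

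To my knowledge, the geometric characterizations in Theorems 1–3 are new, as is Corollary 4 for $1<p<d$.

*Scope.* The sufficient condition of [DV1] also allows non-doubling spaces and functions $\phi$ with only one-sided scaling. Our equivalence is proved under doubling and (1.2). This includes all positive powers and all the regularly varying weights of [DV1, Corollary 2]. Proposition 8 settles the remaining powers $\eta\le0$. Hence (1.1) is characterized in $\mathbb R^d$ for every open set, every power weight and every $p$.

Below, $C$ denotes constants that do not depend on the function, the ball or the scales under consideration.

## 2. Sufficiency of the three-collar inequality

As in [D, DV1], we compare $u$ on one boundary layer with $u$ on a set of much larger weight, and then absorb. In those papers the comparison always goes in one direction, either towards the boundary or away from it. Here we use both directions at once.

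**Proposition 5.** *For a suitable $\tau=\tau(C_\mu,A,a,b,\Lambda)>0$, condition (c) implies (H$_p$) for every $0<p<\infty$, with $R=4(\Lambda+1)/\theta$.*

*Proof.* For $n\in\mathbb Z$ put $r_n=2^n$, and let $Z_n$ be a maximal $r_n/2$-separated subset of $E$. By doubling, $Z_n$ is countable, and each point lies in at most $N_0=N_0(C_\mu,\Lambda)$ of the balls $B(z,\Lambda r_n)$, $z\in Z_n$. Define
$$
f_{n,z}(y)=\mathbf 1_{Y\cap B(z,\Lambda r_n)}(y)\left[\frac1{\phi(r_n)}+\frac{\mathbf 1_{\{\delta_y\le\theta^2r_n\}}}{\phi(\theta^2r_n)}\right],\qquad m_{n,z}=\int f_{n,z}\,d\mu .
$$
Condition (c) says that $M(B(z,r_n),\theta r_n)\le\tau m_{n,z}$.

If $y\in B(z,\Lambda r_n)$, then $r_n>\delta_y/\Lambda$. Summing two geometric series with the help of (1.2), we get for $y\in D$

$$
\sum_{n,z}f_{n,z}(y)\le N_0\sum_{n:\,r_n>\delta_y/\Lambda}\frac1{\phi(r_n)}+N_0\sum_{n:\,\theta^2r_n\ge\delta_y}\frac1{\phi(\theta^2r_n)}\le\frac{C_1}{\phi(\delta_y)}, \tag{2.1}
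$$

where $C_1=N_0A(A\Lambda^b+1)/(1-2^{-a})$. This constant does not depend on $\theta$. Set
$$\tau=(2\cdot4^bAC_1)^{-1}.$$

The layers $L_n=\{x:\theta r_n/4<\delta_x\le\theta r_n/2\}$ partition $D$. Each $x\in L_n$ has $\delta_x\le r_n/4$, and so lies in $B(z,7r_n/8)$ for some $z\in Z_n$. Partition $L_n$ into Borel sets $L_{n,z}\subset B(z,7r_n/8)$, and discard the empty ones. By (1.2) and (c),

$$
\nu(L_{n,z})\le4^bA\,M(B(z,r_n),\theta r_n)\le\frac{m_{n,z}}{2C_1}. \tag{2.2}
$$

Let $x\in L_{n,z}$. The ball $B(x,\delta_x/2)$ is contained in $D\cap B(z,r_n)\cap\{\delta\le\theta r_n\}$. Hence (c) gives
$$
\tau m_{n,z}\ge\frac{\mu(B(x,\delta_x))}{C_\mu\,\phi(\theta r_n)}>0 .
$$
Moreover, $f_{n,z}\le A(1+\theta^{-b})/\phi(\theta r_n)$ and $B(z,\Lambda r_n)\subset B(x,R\delta_x)$. Therefore

$$
\frac{f_{n,z}(y)}{m_{n,z}}\le C\,\frac{\mathbf 1_{Y\cap B(x,R\delta_x)}(y)}{\mu(B(x,\delta_x))}. \tag{2.3}
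$$

For each $p>0$ there is $C_p$ such that
$$|u(x)|^p\le\tfrac32|u(y)|^p+C_p|u(x)-u(y)|^p.$$
Integrate this in $y$ against the probability measure $m_{n,z}^{-1}f_{n,z}\,d\mu$. Then integrate in $x$ over $L_{n,z}$ against $\nu$, and sum over $n$ and $z$. Since $u=0$ outside $D$, estimates (2.1)–(2.3) give
$$
\int_D|u|^p\,d\nu\le\frac34\int_D|u|^p\,d\nu+C\int_D\int_{Y\cap B(x,R\delta_x)}\frac{|u(x)-u(y)|^p}{\mu(B(x,\delta_x))}\,d\mu(y)\,d\nu(x).
$$
For $u\in L^p(\nu)$, the first term on the right can be absorbed. ∎

## 3. Necessity

We test the Hardy inequality with a function that peaks at distance $t$ from the boundary and decays like a small power on both sides. Perturbation by small powers of the distance is familiar from [W, L1].

Fix $p>b$, and put
$$\varepsilon_0=\frac a{2p}<\frac12,\qquad \omega(\xi)=\min\{\xi,\xi^{\varepsilon_0}\}.$$

**Proposition 6.** *Let $K\ge0$ be a symmetric measurable kernel on $Y\times Y$ such that*
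$$
\int_Y\omega\big(\rho(x,y)/h\big)^pK(x,y)\,d\mu(y)\le\frac C{\phi(h)}\qquad\text{for } x\in Y,\ h>0,\ h\ge\delta_x. \tag{3.1}
$$
*Suppose that*
$$
\int_D|u|^p\,d\nu\le c\int_Y\int_Y|u(x)-u(y)|^pK(x,y)\,d\mu(y)\,d\mu(x) \tag{3.2}
$$
*for all $u\in\operatorname{Lip}_0(D)$. Then (d) holds.*

*Proof.* Fix $B=B(z,r)$ with $z\in E$, and fix $0<\ell\le t\le r$. The number $\varepsilon\in(0,\varepsilon_0]$ will be chosen below, independently of $B$, $\ell$ and $t$. Put $\gamma=\varepsilon p\le a/2$.

**Step 1: the test function.** Let $g$ be the continuous function that vanishes on $[0,\ell/2]$, is affine on $[\ell/2,\ell]$, and satisfies
$$g(\xi)=\min\{\xi/t,\ t/\xi\}^\varepsilon\qquad\text{for }\xi\ge\ell .$$
Then $g(\xi)\le\min\{\xi/t,t/\xi\}^\varepsilon$ for all $\xi>0$, and $g$ is Lipschitz with constant $2(\ell/t)^\varepsilon/\ell$. We claim that for $0\le\xi\le\xi'\le\xi+w$,

$$
|g(\xi')-g(\xi)|\le
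\begin{cases}
(\varepsilon/\varepsilon_0)\,g(\xi)\,\omega(w/\xi),&\xi>\ell,\\
2(\ell/t)^\varepsilon\,\omega(w/\ell),&\xi\le\ell .
\end{cases} \tag{3.3}
$$

If $\xi>\ell$, then $g(\xi')/g(\xi)$ lies between $(1+w/\xi)^{-\varepsilon}$ and $(1+w/\xi)^\varepsilon$. By convexity in the exponent, for $v\ge0$,
$$(1+v)^\varepsilon-1\le\frac{\varepsilon}{\varepsilon_0}\big((1+v)^{\varepsilon_0}-1\big)\le\frac{\varepsilon}{\varepsilon_0}\,\omega(v).$$
This proves the first case. If $\xi\le\ell$ and $w\le\ell$, use the Lipschitz bound. If $\xi\le\ell<w$, both values of $g$ lie in $[0,(2w/t)^\varepsilon]$. This proves (3.3).

Now define
$$
\psi(x)=\min\Big\{1,\frac{(\Lambda r-\rho(x,z))_+}{(\Lambda-1)r}\Big\},\qquad G(x)=g(\delta_x),\qquad u=\psi^2G .
$$
Then $u\in\operatorname{Lip}_0(D)$, and $I:=\int_Du^p\,d\nu$ is finite. The function $\psi$ equals $1$ on $B$, vanishes outside $\Lambda B$, and satisfies $|\psi(x)-\psi(y)|\le C\omega(\rho(x,y)/(\Lambda r))$.

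**Step 2: its energy.** If $\psi(x)\ge\psi(y)$, write
$$u(x)-u(y)=(\psi(x)^2-\psi(y)^2)G(x)+\psi(y)^2(G(x)-G(y)).$$
Together with the symmetric case, this shows that for all $x,y$,
$$
\begin{aligned}
|u(x)-u(y)|\le{}&2\big[(\psi G)(x)+(\psi G)(y)\big]\,|\psi(x)-\psi(y)|\\
&+\min\{\psi(x),\psi(y)\}^2\,|G(x)-G(y)| .
\end{aligned}
$$
Insert this in (3.2).

For the first term, use the symmetry of $K$ and (3.1) with $h=\Lambda r$. This is allowed because $\delta_x<\Lambda r$ wherever $\psi(x)\neq0$.

For the second term, symmetry lets us restrict to pairs with $\delta_x\le\delta_y$. Apply (3.3) with $\xi=\delta_x$, $\xi'=\delta_y$ and $w=\rho(x,y)$. Then apply (3.1), with $h=\delta_x$ if $\delta_x>\ell$ and with $h=\ell$ otherwise.

We obtain

$$
I\le\frac{C_2}{\phi(r)}\int_D\psi^pG^p\,d\mu+C_2\,\varepsilon^pI+C_2\Big(\frac\ell t\Big)^\gamma M(\Lambda B,\ell), \tag{3.4}
$$

where $C_2$ is independent of $\varepsilon$. Fix $\varepsilon$ so that $C_2\varepsilon^p\le1/4$.

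**Step 3: the cutoff term.** On $D$, the arithmetic–geometric mean inequality gives
$$
\frac{C_2\psi^p}{\phi(r)}\le\frac{\psi^{2p}}{4\phi(\delta)}+\frac{C_2^2\,\phi(\delta)}{\phi(r)^2}\,\mathbf 1_{\Lambda B}.
$$
On $D\cap\Lambda B$ we have $\phi(\delta)/\phi(r)\le C(\delta/r)^\gamma$ by (1.2), and also $G^p\le(t/\delta)^\gamma$. So the first term on the right of (3.4) is at most $I/4+C(t/r)^\gamma\mu(D\cap\Lambda B)/\phi(r)$. Absorbing $I/2$ yields

$$
I\le C\Big(\frac tr\Big)^\gamma\frac{\mu(Y\cap\Lambda B)}{\phi(r)}+C\Big(\frac\ell t\Big)^\gamma M(\Lambda B,\ell). \tag{3.5}
$$

**Step 4: conclusion.** On $B\cap\{\ell<\delta\le t\}$ we have, since $\gamma\le a$,
$$\frac{u^p}{\phi(\delta)}=\frac{(\delta/t)^\gamma}{\phi(\delta)}\ge\frac1{A\phi(t)}.$$
The rest of the collar contributes $M(B,\ell)\phi(\ell)/\phi(t)$ to $M(B,t)$. Hence
$$M(B,t)\le AI+A(\ell/t)^aM(B,\ell).$$
Together with (3.5), this proves (d). ∎

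### Proof of Theorem 1

*(H$_p$) implies (H$_q$) for all $p,q>0$.* For each $\sigma>0$ there is $C_\sigma$ such that
$$
|\xi^{q/p}-\zeta^{q/p}|^p\le\sigma\xi^q+C_\sigma|\xi-\zeta|^q,\qquad \xi,\zeta\ge0 .
$$
Indeed, by continuity and homogeneity, the first term suffices when $|\xi-\zeta|\le\sigma'\xi$ for a small $\sigma'>0$. Otherwise $\max\{\xi,\zeta\}\le(1+1/\sigma')|\xi-\zeta|$, and the second term suffices.

Given $u\in L^q(\nu)$, apply (H$_p$) to $|u|^{q/p}$ and use this inequality. Since $\mu(B(x,R\delta_x))\le C\mu(B(x,\delta_x))$, the term containing $\sigma$ can be absorbed when $\sigma$ is small.

*(H$_p$) implies (J$_p$).* We have $\operatorname{Lip}_0(D)\subset L^p(\nu)$. If $0<\rho(x,y)<R\delta_x$, then
$$\phi(\rho(x,y))\,\mu(B(x,\rho(x,y)))\le C\phi(\delta_x)\,\mu(B(x,\delta_x)).$$

*(J$_p$) for some $p>b$ implies (d).* Let $K_0$ be the kernel in (J$_p$), set equal to zero on the diagonal. Put $K(x,y)=K_0(x,y)+K_0(y,x)$. By doubling, $K\le(1+C_\mu)K_0$. Splitting into the annuli $2^jh\le\rho(x,y)<2^{j+1}h$ bounds the left side of (3.1) by
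$$
\frac C{\phi(h)}\Big(\sum_{j<0}2^{j(p-b)}+\sum_{j\ge0}2^{-ja/2}\Big).
$$
Both sums converge, so Proposition 6 applies.

*(d) implies (c).* Take $t=\theta r$ and $\ell=\theta^2r$, where $\theta\le1/2$ and $C\theta^\gamma\le\tau$.

Proposition 5 closes the cycle. ∎

## 4. Proof of Theorem 2

Here $\phi(t)=t^\eta$, so we may take $A=1$ and $a=b=\eta$.

Inequalities (1.3) and (1.4) extend from $C_c^\infty(D)$ to $\operatorname{Lip}_0(D)$. Indeed, the mollifications of $u\in\operatorname{Lip}_0(D)$ are uniformly Lipschitz and are eventually supported in a fixed compact subset of $D$. They converge uniformly, and their gradients converge almost everywhere. So dominated convergence applies.

**(i)** Multiply (d) by $t^{-\sigma}$, where $|\sigma|<\min\{\gamma,\eta\}$. This gives (d) for $\phi(t)=t^{\eta+\sigma}$, with $\gamma-|\sigma|$ in place of $\gamma$.

**(ii)** Put $\eta=sp-\beta$, so that $0<\eta<p$. If $|x-y|<R\delta_x$, then
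$$\delta_x^{-\eta-d}\le R^{d+sp}\,\delta_x^\beta\,|x-y|^{-d-sp}.$$
Hence (H$_p$) implies (1.3).

Conversely, (1.3) gives (3.2) with $K(x,y)=(\delta_x^\beta+\delta_y^\beta)|x-y|^{-d-sp}$. For $h\ge\delta_x$, both $\delta_x$ and $\delta_y$ are at most $h+|x-y|$. So the left side of (3.1) is at most
$$
Ch^{-\eta}\int_0^\infty\omega(\xi)^p(1+\xi)^\beta\,\xi^{-1-sp}\,d\xi .
$$
The integral converges because $s<1$ and $\varepsilon_0p=\eta/2$. Proposition 6 gives (d).

**(iii)** Put $\eta=p-\beta>1$. For $q\ge1$, let (G$_q$) denote the inequality
$$
\int_D|u|^q\,d\nu\le c\int_D(\delta|\nabla u|)^q\,d\nu,\qquad u\in\operatorname{Lip}_0(D).
$$
Then (1.4) is (G$_p$). If $q'>q$, then (G$_q$) implies (G$_{q'}$): apply it to $|u|^{q'/q}$ and use Hölder's inequality, as in [L1]. We prove three implications in a cycle.

*(G$_p$) implies $\eta\in\Sigma(D,D)$.* Keeping $\eta$ fixed, we may increase $p$ so that $p\ge\eta+1$. Take $u=\psi^2G$ as in Proposition 6, with $\gamma=\varepsilon p\le\min\{1,\eta/2\}$. Almost everywhere in $D$,
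$$
\delta|\nabla u|\le C\,\frac\delta r\,G\,\mathbf 1_{\Lambda B}+\varepsilon u+2\Big(\frac\ell t\Big)^\varepsilon\mathbf 1_{\Lambda B\cap\{\ell/2\le\delta\le\ell\}} .
$$
Since $p-\eta\ge\gamma$, on $D\cap\Lambda B$ we have
$$
(\delta/r)^pG^p\delta^{-\eta}\le r^{-\eta}(\delta/r)^{p-\eta}(t/\delta)^\gamma\le Cr^{-\eta}(t/r)^\gamma .
$$
Insert these bounds in (G$_p$), and fix $\varepsilon$ small enough to absorb the term coming from $\varepsilon u$. This gives (3.5) with $Y=D$. Step 4 of Proposition 6 then gives (d).

*$\Sigma(D,D)\subset\Sigma(D,\mathbb R^d)$.* This follows from Theorem 1, because the right side of (H$_p$) increases with $Y$.

*$\eta\in\Sigma(D,\mathbb R^d)$ implies (G$_1$), and hence (G$_p$).* For $u\in C_c^\infty(D)$, integration along rays gives
$$
\int_{B(x,h)}|u(x)-u(y)|\,dy\le\frac{h^d}d\int_{B(x,h)}\frac{|\nabla u(y)|}{|x-y|^{d-1}}\,dy .
$$
By (H$_1$) with $Y=\mathbb R^d$ and Fubini's theorem,
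$$
\int_D|u|\,d\nu\le C\int_D|\nabla u(y)|\int_{\{x:\,|x-y|<R\delta_x\}}\frac{\delta_x^{-\eta}}{|x-y|^{d-1}}\,dx\,dy .
$$
In the inner integral, $\delta_y+|x-y|\le(1+2R)\delta_x$. Since $\eta>1$, that integral is at most
$$C\int_0^\infty(\delta_y+\xi)^{-\eta}\,d\xi\le C\delta_y^{1-\eta}.$$
This proves (G$_1$). ∎

## 5. Proof of Theorem 3

Put $n(B,t)=t^\alpha N(B,t)$. We use the standard volume bound: if $B$ is contained in a closed ball of radius $h$, then $N(B,t)\le(1+2h/t)^d$.

**Lemma 7.** *Suppose that $E$ satisfies the $\alpha$-dichotomy up to scale $\Delta$. Then there are $C,\gamma>0$ such that, for $B=B(z,r)$ with $z\in E$ and $0<\ell\le t\le r\le\Delta$,*
$$
n(B,t)\le C(t/r)^\gamma r^\alpha+C(\ell/t)^\gamma\,n(4B,\ell).
$$

*Proof.* Covering numbers are integers, so there is $q\in(0,1)$ such that the covering number in the definition of a thin ball is at most $q\theta^{-\alpha}$. Put $r_j=\theta^jr$ and $a_j=n(B,r_j)$, so that $a_0=r^\alpha$. Choose $k\ge1$ with $r_k<t\le r_{k-1}$.

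Fix $0\le j<k$. Let $\{B_i\}$ be a cover of $E\cap B$ by the least possible number of balls of radius $r_j$ centred in $E$. Each $B_i$ meets $B$, so $2B_i\subset4B$.

No point $y$ lies in more than $9^d$ of the balls $3B_i$. Otherwise the corresponding balls $B_i$, which all lie in $B(y,4r_j)$, could be replaced by at most $9^d$ balls, contradicting minimality.

Since $\ell\le r_j$, a ball of radius $\ell$ that meets $2B_i$ has its centre in $3B_i$. Consequently,
$$\sum_iN(2B_i,\ell)\le9^dN(4B,\ell).$$
If $F_j$ is the number of fat balls among the $B_i$, it follows that $c\,F_j(r_j/\ell)^\lambda\le9^dN(4B,\ell)$. Hence
$$
F_jr_j^\alpha\le C(\ell/r_j)^{\lambda-\alpha}n(4B,\ell)\le C(\ell/t)^{\lambda-\alpha}n(4B,\ell).
$$

Now cover each $E\cap B_i$ by balls of radius $r_{j+1}$. A fat ball needs at most $(1+2/\theta)^d$ of them. Every other ball is thin and needs at most $q\theta^{-\alpha}$. Therefore
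$$
a_{j+1}\le q\,a_j+C(\ell/t)^{\lambda-\alpha}n(4B,\ell).
$$
Iterating gives
$$a_k\le q^kr^\alpha+\frac C{1-q}\,(\ell/t)^{\lambda-\alpha}n(4B,\ell).$$
Finally, $n(B,t)\le\theta^{-|\alpha|}a_k$, and $q^k\le(t/r)^{\gamma_1}$ with $\gamma_1=\log q/\log\theta>0$. Take $\gamma=\min\{\gamma_1,\lambda-\alpha\}$. ∎

We prove both parts of Theorem 3 together, with the following choices.

* In (i): $Y=\mathbb R^d$, $E=\mathbb R^d\setminus D$ and $\Delta=\infty$.
* In (ii): $Y=D$, $E=\partial D$ and $\Delta=\operatorname{diam}D$.

In both cases $\delta_y=\operatorname{dist}(y,E)$ for $y\in Y$. Also, for some $\kappa>0$, we have $|Y\cap B(z,t)|\ge\kappa t^d$ whenever $z\in E$ and $t\le\Delta$. It follows that for $t\le\Delta$ and all $r>0$,

$$
M(B(z,r),t)\le C\,n(B(z,r+t),t),\qquad n(B(z,r),t)\le C\,M(B(z,r+t),t). \tag{5.1}
$$

For the first inequality, take a cover of $E\cap B(z,r+t)$ by balls of radius $t$. The doubled balls cover $Y\cap B(z,r)\cap\{\delta\le t\}$.

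For the second, take a maximal $t$-separated subset of $E\cap B(z,r)$. It has at least $N(B(z,r),t)$ points. The balls of radius $t/2$ about these points are disjoint, and each contains a part of $Y\cap B(z,r+t)\cap\{\delta\le t\}$ of measure at least $\kappa(t/2)^d$.

When $\Delta<\infty$, write $M(t)=M(\mathbb R^d,t)$ and $n(t)=n(\mathbb R^d,t)$. By (5.1), these are comparable for $t\le\Delta$. The lower Minkowski dimension of $E$ exceeds $\alpha$ if and only if there are $C,\gamma>0$ such that

$$
1\le C(\ell/\Delta)^\gamma\,n(\ell),\qquad0<\ell\le\Delta . \tag{5.2}
$$

**Necessity.** Assume (d). Let $B=B(z,r)$ with $z\in E$ and $r\le\Delta$, and let $\theta\le1/4$ and $\ell\le\theta r$. Apply (d) with $\Lambda=6/5$ to the ball $B(z,5r/4)$, and use (5.1) on both sides. This gives
$$
n(B,\theta r)\le C\theta^\gamma r^\alpha+C\Big(\frac\ell{\theta r}\Big)^\gamma n(2B,\ell),
$$
with $C$ independent of $\theta$. Fix $\theta$ so that $C\theta^\gamma\le1/2$.

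If $B$ is not thin, then $n(B,\theta r)\ge r^\alpha$. Hence
$$N(2B,\ell)\ge c\,(r/\ell)^{\alpha+\gamma}\qquad\text{for }\ell\le\theta r .$$
Since $N(2B,\ell)\ge1$, the same bound holds for $\theta r<\ell\le r$ after decreasing $c$. Thus $B$ is fat, with $\lambda=\alpha+\gamma$.

If $\Delta<\infty$, take $t=\Delta$ in (d) and let $r\to\infty$. We obtain $|D|\Delta^{-\eta}\le C(\ell/\Delta)^\gamma M(\ell)$, which gives (5.2).

**Sufficiency.** We verify (d) with $\Lambda=9$. If $r\le\Delta/2$, then (5.1) and Lemma 7, applied to $2B$, give
$$
M(B,t)\le C\,n(2B,t)\le C(t/r)^\gamma r^\alpha+C(\ell/t)^\gamma M(9B,\ell).
$$
Since $r^\alpha\le\kappa^{-1}|Y\cap B|\,r^{-\eta}$, this proves (d) for such balls.

It remains to treat $\Delta<\infty$ and $r>\Delta/2$. Then $Y=D\subset9B$, so it suffices to prove

$$
M(t)\le C(\ell/t)^\gamma M(\ell),\qquad0<\ell\le t. \tag{5.3}
$$

Choose $\gamma\le\eta$ small enough that both Lemma 7 and (5.2) hold.

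Suppose first that $t\le\Delta$. Cover $E$ by at most $3^d$ balls of radius $\Delta$ centred in $E$, and apply Lemma 7 to each. Using (5.2), we find
$$
n(t)\le C\Delta^\alpha+C(\ell/t)^\gamma n(\ell)\le C(\ell/t)^\gamma n(\ell),
$$
which gives (5.3). If $\Delta\le\ell\le t$, then $M(t)=(\ell/t)^\eta M(\ell)$. If $\ell<\Delta<t$, combine these two cases through the scale $\Delta$. This proves (5.3), and with it Theorem 3. ∎

## 6. An example, and the remaining power weights

**Example.** Let $d\ge2$ and
$$D=\mathbb R^d\setminus\bigcup_{j\ge2}\overline B(2^je_1,1).$$
This set is plump, with $\overline{\dim}_A\,\partial D=d-1$ and $\underline{\dim}_A\,\partial D=0$. So [DV1] gives (1.1) only for $\eta<1$ and for $\eta>d$. We claim that
$$\Sigma(D,D)=(0,\infty)\setminus\{1,d\}.$$

Let $1<\eta<d$, so that $0<\alpha<d-1$. If $\theta r\ge4$, then $N(B(z,r),\theta r)\le C\log(2/\theta)$, which is less than $\theta^{-\alpha}$ for small $\theta$. Fix such a $\theta$. Then every ball with $r\ge4/\theta$ is thin. Every ball with $r<4/\theta$ is fat, with $\lambda=d-1$ and $c=c(\theta,d)$. Theorem 3(ii) gives $\eta\in\Sigma(D,D)$.

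If $\eta=1$, no ball can be fat. If all balls were thin, iteration would give $\overline{\dim}_A\,\partial D<d-1$, which is false. If $\eta=d$, no ball can be thin. If all balls were fat, we would have $\underline{\dim}_A\,\partial D>0$, which is also false. This proves the claim.

For $1<\eta<d$, the complement of $D$ is also not the union of a fat set and a thin set, as in [L2, §7]. Indeed, every subset of the complement with positive lower Assouad dimension is bounded, and what remains has upper Assouad dimension $d$.

Finally, we treat the powers excluded by (1.2). In this range (1.1) is either trivial or false.

**Proposition 8.** *Let $X=\mathbb R^d$, $0<p<\infty$, and $\phi(t)=t^\eta$ with $\eta\le0$. Then (1.1) holds for some $c,R>0$ and all $u\in L^p(\nu)$ if and only if $\limsup_{|x|\to\infty}\delta_x/|x|>0$.*

*Proof.* Suppose the upper limit is positive. Choose $\kappa\in(0,1)$ and points $x_j$ with $\delta_{x_j}\ge\kappa|x_j|$ and $|x_{j+1}|\ge3|x_j|>0$. The balls $B_j=B(x_j,\kappa|x_j|/2)\subset D$ are disjoint. For large $j$ and $x\in B_j$, we have $\kappa|x_j|/2\le\delta_x\le2|x_j|$. With $R=4/\kappa$, it follows that $B(x,R\delta_x)\supset B(0,|x_j|/2)$.

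Let $u\in L^p(\nu)$ be nonzero. There are $\sigma>0$ and a bounded set $F\subset D$ of positive measure on which $|u|\ge2\sigma$. Since $\eta\le0$ and $\nu(\{|u|>\sigma\})<\infty$, we have $|u|\le\sigma$ on at least half of $B_j$ for all large $j$. Each such $B_j$ contributes at least a fixed positive multiple of $\sigma^p|F|$ to the right side of (1.1). That side is therefore infinite, and (1.1) holds.

Suppose instead that $\delta_x=o(|x|)$. Then
$$\sigma_k:=\sup_x\frac{\delta_x}{k+|x|}\to0\qquad\text{as }k\to\infty.$$
Fix $m>(d-\eta)/p$ and put $u_k(x)=(k+|x|)^{-m}$ on $D$, so that $u_k\in L^p(\nu)$. Fix any $R$. For large $k$, and for $x,y\in D$ with $|x-y|<R\delta_x$, we have $|u_k(x)-u_k(y)|\le C\sigma_ku_k(x)$. So the right side of (1.1) is at most $C\sigma_k^p$ times the left side, and (1.1) fails. ∎

## References

[A] A. Ancona, *On strong barriers and an inequality of Hardy for domains in $\mathbb R^n$*, J. London Math. Soc. (2) 34 (1986), 274–290.

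[CFXYYZ] Y. Chen, R. L. Frank, J. Xiao, D. Yang, W. Yuan, Y. Zhang, *Sharp fractional capacitary-distance Hardy inequalities*, arXiv:2611.22706.

[D] B. Dyda, *A fractional order Hardy inequality*, Illinois J. Math. 48 (2004), 575–588.

[DV1] B. Dyda, A. V. Vähäkangas, *A framework for fractional Hardy inequalities*, arXiv:1305.5181.

[DV2] B. Dyda, A. V. Vähäkangas, *Characterizations for fractional Hardy inequality*, arXiv:1308.1886.

[EK] S. Eriksson-Bique, J. Kline, *Self-improvement of fractional Hardy inequalities in metric measure spaces via hyperbolic fillings*, arXiv:2412.02848.

[ILTV] L. Ihnatsyeva, J. Lehrbäck, H. Tuominen, A. V. Vähäkangas, *Fractional Hardy inequalities and visibility of the boundary*, arXiv:1305.4616.

[IMV] L. Ihnatsyeva, K. Mohanta, A. V. Vähäkangas, *Fractional Hardy inequalities and capacity density*, arXiv:2404.05222.

[KS] R. Korte, N. Shanmugalingam, *Equivalence and self-improvement of $p$-fatness and Hardy's inequality, and association with uniform perfectness*, arXiv:0709.2013.

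[KZ] P. Koskela, X. Zhong, *Hardy's inequality and the boundary size*, Proc. Amer. Math. Soc. 131 (2003), 1151–1158.

[L1] J. Lehrbäck, *Self-improving properties of weighted Hardy inequalities*, Adv. Calc. Var. 1 (2008), 193–203.

[L2] J. Lehrbäck, *Hardy inequalities and Assouad dimensions*, J. Anal. Math. 131 (2017), 367–398.

[LS] J. Lehrbäck, N. Shanmugalingam, *Quasiadditivity of variational capacity*, arXiv:1211.6933.

[Le] J. L. Lewis, *Uniformly fat sets*, Trans. Amer. Math. Soc. 308 (1988), 177–196.

[W] A. Wannebo, *Hardy inequalities*, Proc. Amer. Math. Soc. 109 (1990), 85–95.
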